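\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Hydraulic falls over weirs of arbitrary size\\ in the steady Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study steady, planar, irrotational flow under gravity over an obstacle in a channel of finite depth.
A hydraulic fall is a waveless flow that is subcritical upstream and supercritical downstream.
Such flows have been computed since the 1980s, but their existence over obstacles that are not small has remained open.
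We prove that, for every discharge, a hydraulic fall exists over every obstacle on a flat bed that has a straight upstream face and a non-rising lee side.
The height, the length, and the inclination of the face (up to vertical) are arbitrary, so the class includes triangles, trapezoids, and rectangular blocks.
The free surface descends strictly, and the discharge coefficient is at least $1/\sqrt2$.
We also treat steps and drops.
The proof uses degree theory.
Its main ingredient is an inequality in the hodograph plane that preserves the monotonicity of the surface in the subcritical region, where the maximum principle fails.
\end{abstract}

\section{Introduction}

A slow stream that meets a weir speeds up over the crest and leaves as a thin, fast sheet.
The flow is subcritical upstream, supercritical downstream, and free of waves on both sides.
It is known as a hydraulic fall.
Its discharge and its upstream level cannot be prescribed independently, which is why weirs serve as flow meters.
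In shallow water theory, the flow is critical at the crest, and this condition gives the classical weir formula \cite{H66}.

For the Euler equations, these flows are known mainly from computations.
Vanden-Broeck and Keller \cite{VK87} computed flows over thin and broad-crested weirs.
Hydraulic falls were found by Forbes \cite{F88} over a semicircle, by Dias and Vanden-Broeck \cite{DV89} over triangles, and by Gazizov and Maklakov \cite{GM04} over inclined steps.
See \cite{BVD05,DV02} for their place among the other steady flows, and \cite{KB24} for a numerical study of their stability.

The rigorous theory has two parts.
Small localized disturbances of a uniform stream are treated in \cite{B80,K88,M86}; in particular, the center manifold reductions of Mielke and Kirchg\"assner apply when the Froude number is close to one.
Large solutions have been constructed by degree theory and global bifurcation, following the work \cite{AT81,KN78} on unforced waves.
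For forced flows on an infinite channel, these constructions use supercritical end states.
Examples are the solitary waves of Wheeler \cite{W15} and, recently, the fronts of Chu, Wang, and Zhang \cite{CWZ26}, which are generated by a surface pressure and join two supercritical streams.
We know of no published existence proof for a hydraulic fall over an obstacle that is not small.

The difficulty lies in the subcritical end.
If the streamwise coordinate is regarded as time, then the downstream state is a saddle, whereas the upstream state has a pair of imaginary eigenvalues.
A connection between them must avoid exciting these waves.
Moreover, the usual a priori bounds rest on the monotonicity of the surface, and the maximum principle does not preserve monotonicity where the flow is subcritical.

In this article, we overcome this difficulty for the following bottoms.

\begin{definition}
A {\rm weir} is a curve $\mathbf b:\R\to\mathbb C$ with $\mathbf b'(s)=e^{i\alpha(s)}$, where $\alpha$ is measurable and, for some $\ell,s_*>0$ and $\beta\in(0,\frac\pi2]$,
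\[
\alpha=0\ \text{ for } s<-\ell,\qquad \alpha=\beta\ \text{ for } -\ell<s<0,\qquad -\tfrac\pi2\le\alpha\le0\ \text{ for } s>0,\qquad \alpha=0\ \text{ for } s>s_*.
\]
The parts $s<-\ell$, $-\ell<s<0$, and $s>0$ are the {\rm bed}, the {\rm face}, and the {\rm lee side}.
The points $s=-\ell$ and $s=0$ are the {\rm foot} and the {\rm crest}.
\end{definition}

We put the bed at $y=0$.
The crest is then at height $b=\ell\sin\beta$, and the lee side ends at a level $b_+\le b$.
Let $g>0$ be the gravitational acceleration, $Q>0$ the discharge, and $\mathbb S=\{\zeta=\phi+i\psi: 0<\psi<Q\}$ the strip of the complex potential.

\begin{definition}\label{def:flow}
A {\rm steady flow} with head $H$ is an injective holomorphic map $z=x+iy$ on $\mathbb S$, continuous on $\overline{\mathbb S}$, with the following properties.
It maps the lower edge monotonically onto the weir.
It extends holomorphically across the upper edge with $z'\neq0$, and maps that edge to a simple curve, the free surface, disjoint from the weir.
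The complex velocity $w=u-iv=1/z'$ satisfies
\begin{equation}\label{eq:bern}
\tfrac12|w|^2+gy=gH\qquad\text{on the free surface}.
\end{equation}
The flow is {\rm waveless} if $w$ tends uniformly to constants $U_\pm>0$ as $\phi\to\pm\infty$.
Its Froude numbers are then $F_\pm=(U_\pm^3/gQ)^{1/2}$, and it is a {\rm hydraulic fall} if $F_-<1<F_+$.
\end{definition}

Our first theorem gives existence without any smallness assumption.

\begin{theorem}\label{thm:1}
For every weir and all $g,Q>0$, there is a waveless steady flow in which the elevation $y$ decreases strictly along the free surface.
\end{theorem}

Our second theorem identifies the end states and bounds the discharge.
Let $h_c=(Q^2/g)^{1/3}$ be the critical depth, and define the discharge coefficient by $Q=C_d\sqrt g\,(\frac23(H-b))^{3/2}$.
Shallow water theory predicts $C_d=1$.

\begin{theorem}\label{thm:2}
The flow in Theorem~\ref{thm:1} can be chosen with the following properties.
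\begin{enumerate}
\item[(i)] If $b_+=0$, then it is a hydraulic fall.
\item[(ii)] In general, $F_-<1$ if $b_+\ge0$ or $b\ge h_c$. Also, $F_+>1$ if $b_+\le0$, and $F_+\ge1$ in all cases.
\item[(iii)] If $F_-<1$, then $H-b\le3\,(Q^2/4g)^{1/3}$. Equivalently, $C_d\ge1/\sqrt2$.
\end{enumerate}
\end{theorem}

The proofs follow the curve on which the vertical velocity vanishes.
It runs from upstream infinity to the crest, and it touches the surface if strict monotonicity is lost.
We evaluate one integral along the arc before the first contact in two ways.
The fluid above the arc makes the integral negative, and the fluid below the arc makes it non-negative.
The second evaluation requires a sign condition.
We obtain it from the flow force flux functions of Kozlov, Lokharu, and Wheeler \cite{KLW21}, with a free reference speed as in Lokharu \cite{L20}.
Our use of an integrated stream function in the hodograph plane is akin to the method of Brezis and Stampacchia \cite{BS76}.
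With monotonicity in hand, we continue the solution from $g=0$ to any $g>0$.

\begin{remark}
We do not address uniqueness or stability.
The face must be straight, so the semicircle of \cite{F88} is not covered.
When $b_+>0$, we do not exclude the borderline case $F_+=1$.
As always in potential flow, the speed is unbounded at convex corners.
\end{remark}

The plan of the article is the following.
Section~\ref{sec:eq} derives an integral equation for polygonal bottoms.
Section~\ref{sec:nodal} studies the nodal curve, and Section~\ref{sec:strict} shows that it cannot touch the surface.
Section~\ref{sec:degree} contains the a priori bounds and the degree argument.
Theorems~\ref{thm:1} and \ref{thm:2} are proven in Sections~\ref{sec:pf1} and \ref{sec:pf2}, and Section~\ref{sec:ex} applies them to triangles.
Two technical lemmas are proven in the appendices.

\section{The integral equation for polygonal chutes}\label{sec:eq}

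In this section, we reduce the problem to an equation on the upper edge of the strip.
We rescale time so that $Q=1$, and we call the edges $\psi=1$ and $\psi=0$ the top and the bottom.

\subsection{Chutes and their conformal representation}

We begin with bottoms that descend forever.
A {\it chute} has the bed and the face of a weir, followed by straight sides of lengths $\ell_2,\dots,\ell_n$ and by one infinite side.
Their inclinations $\alpha_2,\dots,\alpha_{n+1}$ lie in $(-\frac\pi2,0)$.
We set $\alpha_0=0$, $\alpha_1=\beta$, and $\ell_1=\ell$.

Write $w=e^f$, where $f=\tau-i\theta$.
Thus, $q=e^\tau$ is the speed and $\theta$ is the inclination of the velocity.
The unknowns are the upstream speed $U>0$, the preimages $\phi_0=-d<\phi_1=0<\dots<\phi_n$ of the vertices, and the function $\mu=\tau_\phi(\cdot,1)$.
We take $\mu$ in the Banach space $X$ of measurable functions with finite norm
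\[
\|\mu\|_X=\operatorname*{ess\,sup}_{\phi<0}e^{-\pi\phi}|\mu|+\operatorname*{ess\,sup}_{\phi>0}(1+\phi)^{1/2}|\mu|.
\]
Let $B$ be the step function with values $\alpha_0,\dots,\alpha_{n+1}$ and jumps at the $\phi_j$, and let $\nu(\phi)=\int_{-\infty}^\phi\mu$.
The function with $\tau=\log U+\nu$ on the top and $\theta=B$ on the bottom is $f=f_1+f_2$, where
\begin{equation}\label{eq:f}
f_1=\log U+\int_\R\frac{\nu(\xi)\,d\xi}{2\cosh\frac\pi2(\zeta-\xi)},\qquad
f_2=\int_\R\frac{B(\xi)\,d\xi}{2\sinh\frac\pi2(\zeta-\xi)}.
\end{equation}
Its imaginary part is bounded.
Near $\phi_j$,
\begin{equation}\label{eq:corner}
f=\pi^{-1}(\alpha_{j+1}-\alpha_j)\log(\zeta-\phi_j)+\text{a holomorphic function}.
\end{equation}
Since $|\alpha_{j+1}-\alpha_j|<\pi$, the primitives of $w$ and $1/w$ are continuous on $\overline{\mathbb S}$.
As $\phi\to+\infty$,
\begin{equation}\label{eq:down}
\theta\to\alpha_{n+1},\qquad \tau(\phi,\psi)-\tau(\phi,1)\to0,
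\end{equation}
uniformly in $\psi$ and for $\mu$ and the $\phi_j$ in bounded sets.

Let $\Theta=-\theta(\cdot,1)$ be the angle of descent of the surface.
With the positive kernels $T(\xi)=\frac1\pi\log\coth\frac{\pi|\xi|}4$ and $S(\xi)=1/(2\cosh\frac{\pi\xi}2)$, formula \eqref{eq:f} gives
\begin{equation}\label{eq:Theta}
\Theta=T*\mu-S*B,\qquad \tau(\cdot,0)=\log U+S*\nu+\Re f_2(\cdot,0).
\end{equation}
We write $\hat h(\lambda)=\int_\R e^{-\lambda\xi}h(\xi)\,d\xi$, and we set $\tilde T=T-\frac2\pi e^{\pi\xi/2}$ and $\tilde S=S-e^{\pi\xi/2}$.
These two kernels are $O(e^{3\pi\xi/2})$ as $\xi\to-\infty$, and their products with $e^{-\pi\xi}$ lie in $L^1\cap L^2$.
We have
\begin{equation}\label{eq:M}
\Theta=\tilde T*\mu-\tilde S*B+Me^{\pi\phi/2},\qquad M:=\tfrac2\pi\hat\mu(\tfrac\pi2)-\hat B(\tfrac\pi2).
\end{equation}

\subsection{Descending solutions}

For $g\ge0$, we study the system
\begin{equation}\label{eq:main}
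\mu=\frac{g\sin\Theta}{U^3+3g\int_{-\infty}^\phi|\sin\Theta|},\qquad M=0.
\end{equation}

\begin{definition}
A solution $(\mu,U,B)$ of \eqref{eq:main} is {\rm descending} if $0\le\Theta\le\pi$, and {\rm strictly descending} if $0<\Theta<\pi$.
\end{definition}

For a descending solution, integration of \eqref{eq:main} gives
\begin{equation}\label{eq:top}
q^3=U^3+3g\int_{-\infty}^\phi\sin\Theta,\qquad \theta_\psi=-\mu=ge^{-3\tau}\sin\theta\qquad\text{on the top}.
\end{equation}
Hence, $\frac12q^2+gy$ is constant there, where $z$ is defined by $z'=1/w$.
For $g>0$, this is \eqref{eq:bern} with $H=U^{-1}+U^2/2g$.
The side lengths of the chute will be prescribed only in Section~\ref{sec:degree}.

By \eqref{eq:Theta} and \eqref{eq:main}, $\mu$ is H\"older continuous, so $f$ is $C^1$ up to the top.
Lewy's theorem \cite{L52} states that a harmonic function continues across a line if it is $C^1$ up to the line and its normal derivative there is an analytic function of itself and its conjugate.
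Thus, for a descending solution, $f$ is holomorphic across the top.

The next two lemmas are proven in Appendices~\ref{app:A} and \ref{app:B}.

\begin{lemma}\label{lem:up}
Let $(\mu,U,B)$ solve \eqref{eq:main}, let $a=g/U^3$, and let $\kappa\in(\pi,\frac{3\pi}2]$ be the root of $\kappa\cos\kappa=a\sin\kappa$.
Then,
\begin{equation}\label{eq:asym}
\theta=Ae^{\kappa\phi}\sin\kappa\psi+O(e^{7\pi\phi/4})\qquad\text{as }\phi\to-\infty,
\end{equation}
together with first derivatives.
The constant $A$ depends continuously on $g$ and on the solution, and the remainder estimate is locally uniform.
Moreover, $\hat\Theta(\pi)=\hat B(\pi)$.
If the solution is descending, then $A>0$.
\end{lemma}

\begin{lemma}\label{lem:zyg}
There is an absolute constant $C$ such that, on every interval $I$ of the bottom of length one,
$\int_I|\Re f_2|\le C$ and $\int_I\exp(-\frac32\Re f_2)\le C$.
\end{lemma}

\section{The nodal curve, the flow force functions, and the hodograph equation}\label{sec:nodal}

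In this section and the next, $g>0$, and we fix a descending solution.
We set $\tau_0=\log U$.
The words bed, face, foot, and crest also refer to the corresponding parts of the bottom of $\mathbb S$.

\subsection{The nodal curve}

\begin{lemma}\label{lem:nodal}
The set $D=\{\theta>0\}$ is bounded by the bed, the face, and a simple, piecewise analytic curve $\Gamma$ from $\phi=-\infty$ to the crest.
The curve $\Gamma$ meets the bottom only at the crest, and it meets the top exactly at the zeros of $\Theta$.
The function $f$ maps $D$ conformally onto the strip $\{-\beta<\Im f<0\}$.
The face corresponds to the lower edge, the bed to the ray $(-\infty,\tau_0)$, and $\Gamma$ to the ray $(\tau_0,\infty)$.
\end{lemma}

\begin{proof}
The bounded harmonic function $\theta$ is non-positive on all of $\partial\mathbb S$ except the face.
By the maximum principle, every component of $D$ is adjacent to the face, so $D$ is connected.
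By the minimum principle, it is simply connected.

By \eqref{eq:asym} with $A>0$, the part of $D$ far upstream lies between the bed and a single curve asymptotic to $\psi=\pi/\kappa$.
By \eqref{eq:corner}, $\theta>0$ near the foot, and a single nodal arc enters the crest.
Also, $\theta<0$ near the lee side and for large $\phi$.
A path in $D$ from the far upstream bed to the foot encloses a region in which $\theta>0$, so the whole bed lies in $\partial D$.

At every other zero of $\theta$ on $\partial D$, the function $\theta$ is analytic, and $D$ is locally a finite union of sectors.
There is only one sector.
Otherwise, a loop through the point and two of the sectors, lying in $D$ elsewhere, would enclose points with $\theta<0$.
Therefore, $D$ is a Jordan domain in the strip compactified at $\phi=-\infty$, and $\Gamma$ is the remaining arc of its boundary.
At a zero of $\Theta$, we have $\theta=\theta_\psi=0$ by \eqref{eq:top}.
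By Hopf's lemma, $\theta$ takes positive values nearby, so the point lies on $\Gamma$.

Finally, $\theta/\beta$ is the harmonic measure of the face in $D$.
Hence, up to a real constant, $f$ is the conformal map of $D$ onto the strip that takes the face to the lower edge.
It extends to a homeomorphism of the boundaries by Carath\'eodory's theorem.
The foot, the point $\phi=-\infty$, and the crest correspond to $\tau=-\infty$, $\tau_0$, and $+\infty$.
\end{proof}

We parametrize $\Gamma$ by $\tau\in(\tau_0,\infty)$.
On it, $v=0$ and $u=e^\tau$.
Let $\Psi(\tau)$ be the value of $\psi$ on $\Gamma$, extended by zero for $\tau<\tau_0$.
Then, $0\le\Psi\le1$, and $\psi\circ f^{-1}$ is the bounded harmonic function with boundary values $\Psi$ on the upper edge and $0$ on the lower edge.

\subsection{The flow force functions}

Let $Y=y-H$ and $m=1-\psi$.
On the top, $q^2=-2gY$, and so $\Im(w^2dz)=-q^2dY=d(gY^2)$.
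Let $\Sigma$ be the primitive of $\Im(w^2dz)$ that equals $gY^2$ on the top.
For $c>0$, define the harmonic function
\[
\Phi_c=c^2Y+2cm+\Sigma+\frac{c^4}{4g}.
\]
Up to normalization, this is the flow force flux function of \cite{KLW21,L20}.
It satisfies
\begin{equation}\label{eq:Phi}
d\Phi_c=\Im\big((w-c)^2dz\big),\qquad \Phi_c=g\Big(Y+\frac{c^2}{2g}\Big)^2\ge0\quad\text{on the top}.
\end{equation}
On the bottom, away from the vertices,
\begin{equation}\label{eq:Phib}
\partial_\phi\Phi_c=\frac{c^2-q^2}q\sin B,\qquad \partial_\psi\Phi_c=\frac{c^2+q^2}q\cos B-2c.
\end{equation}

\begin{lemma}\label{lem:nomin}
As $\phi\to+\infty$, $\Phi_c\to+\infty$ uniformly.
Relative to $\overline{\mathbb S}$, the function $\Phi_c$ has no local minimum at a point of the bottom with $\phi>-d$ and $\phi\ne0$.
\end{lemma}

\begin{proof}
By \eqref{eq:down} and \eqref{eq:top}, $q\to\infty$.
Then, $\Phi_c\sim q^4/4g$ on the top, while $\partial_\psi\Phi_c=O(q)$.
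This proves the first claim.
Next, $B\neq0$ for $\phi>-d$.
At a local minimum on a side, \eqref{eq:Phib} forces $q=c$.
But then $\partial_\psi\Phi_c=2c(\cos B-1)<0$, which is impossible.
At a true corner of the lee side, $q$ tends to $0$ or to $\infty$, and $\sin B<0$ on both sides.
Thus, $\Phi_c$ is strictly monotone along the bottom there.
\end{proof}

\begin{lemma}\label{lem:pos}
If $\zeta_0\in\Gamma$ and $c=u(\zeta_0)$, then $\Phi_c(\zeta_0)\ge0$.
\end{lemma}

\begin{proof}
Suppose that $\gamma=\Phi_c(\zeta_0)<0$.
Then, $\zeta_0$ is an interior point.
Let $\mathcal C$ be a component of $\{\Phi_c<\gamma\}$ in $\overline{\mathbb S}$.
It does not meet the top.
We claim that it contains the bed or the crest.
Note that $\Phi_c$ is constant on the bed.
If $\mathcal C$ is unbounded, then it extends to $\phi=-\infty$.
There, $\partial_\psi\Phi_c\to(c-U)^2/U>0$, since $c>U$, and so $\mathcal C$ contains the bed.
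If $\mathcal C$ is bounded, then $\Phi_c$ attains its minimum over $\mathcal C$ on the bottom, and the claim follows from Lemma~\ref{lem:nomin}.
Hence, there are at most two components.

By \eqref{eq:Phi}, $\Phi_c-\gamma$ vanishes at $\zeta_0$ to order at least three.
Therefore, at least three sectors of $\{\Phi_c<\gamma\}$ meet at $\zeta_0$, and two of them lie in the same component.
A loop through these two sectors encloses a sector with $\Phi_c>\gamma$.
This contradicts the maximum principle.
\end{proof}

\subsection{The hodograph equation and a bound on the head}

We introduce
\[
J=m+u\Big(Y+\frac{q^2}{2g}\Big)\ \text{ on }\overline{\mathbb S},\qquad
Z(\tau)=\frac{\Phi_c}{2c}\Big|_{c=u}\ \text{ on }\Gamma,\qquad \sigma(\tau)=\frac{e^{3\tau}}g.
\]
On $\Gamma$, we have $dm=-u\,dY$, and $d\Phi_c=0$ at the point where $u=c$.
Hence, $d(2uZ)=2J\,du$ and $dJ=(Y+3u^2/2g)\,du$.
Both $Z$ and $J$ tend to zero as $\tau\to\tau_0$, because the flow becomes uniform.
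Together with Lemma~\ref{lem:pos}, this gives
\begin{equation}\label{eq:Z}
Z'+Z=J,\qquad Z''-Z=\sigma-m=\Psi-(1-\sigma),\qquad Z(\tau_0)=Z'(\tau_0)=0,\qquad Z\ge0.
\end{equation}
In particular, since $m\ge0$,
\begin{equation}\label{eq:Zint}
Z(\tau)=\int_{\tau_0}^\tau\sinh(\tau-s)\,(\sigma-m)(s)\,ds\le\frac{\sigma(\tau)}8.
\end{equation}

\begin{corollary}\label{cor:head}
Let $b$ be the height of the crest. If $U^3\le4g$, then $H-b\le3(4g)^{-1/3}$.
\end{corollary}

\begin{proof}
On $\Gamma$, $dy=e^{-\tau}d\Psi$, and $y-e^{-\tau}\Psi\to0$ as $\tau\to\tau_0$.
Hence, $b=\int_{\tau_0}^\infty e^{-s}\Psi\,ds$.
For $c=e^\tau\ge U$, \eqref{eq:Z} and \eqref{eq:Zint} give
\[
0\le\frac{2Z}c\le b-\int_U^c\Big(\frac1{u^2}-\frac1{c^2}\Big)\Big(1-\frac{u^3}g\Big)du
=b-H+\frac2c+\frac{c^2}{4g}-\frac U{c^2}\Big(1-\frac{U^3}{4g}\Big).
\]
Now, take $c^3=4g$.
\end{proof}

\section{Strict monotonicity of the free surface}\label{sec:strict}

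This section is devoted to the central step of the argument.

\begin{proposition}\label{prop:strict}
For $g>0$, every descending solution is strictly descending.
\end{proposition}

If $\Theta=\pi$ at some point, then $\theta$ attains its minimum there, and $\theta_\psi=0$ by \eqref{eq:top}.
This contradicts Hopf's lemma.
Suppose next that $\Theta$ has a zero.
Let $\Gamma_1$ be the arc of $\Gamma$ from $\phi=-\infty$ to its first point on the top, and let $\tau_1$ be the parameter of that point.
Then,
\begin{equation}\label{eq:touch}
Z(\tau_1)=Z'(\tau_1)=0.
\end{equation}
Consider
\[
\mathcal I=\int_{\Gamma_1}J\,dx.
\]
This integral converges absolutely, since $J$ decays exponentially upstream.
Lemmas~\ref{lem:above} and \ref{lem:below} show that $\mathcal I<0$ and $\mathcal I\ge0$, and this contradiction proves the proposition.

\subsection{The fluid above the nodal arc}

\begin{lemma}\label{lem:above}
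$\mathcal I<0$.
\end{lemma}

\begin{proof}
Define the one-form
\[
\Omega=J\,dx+\frac1{2g}\big(4um+\Sigma-gY^2\big)\,dv.
\]
It vanishes along the top, and it equals $J\,dx$ along $\Gamma_1$.
We have $dm=v\,dx-u\,dY$ and $d\Sigma=(u^2-v^2)\,dY-2uv\,dx$.
With $G=Y+(3u^2+v^2)/2g$, it follows that
\[
dJ=v\,dx+G\,du+\frac{uv}g\,dv,\qquad
\frac1{2g}d\big(4um+\Sigma-gY^2\big)=\frac{2m}g\,du-G\,dY+\frac{uv}g\,dx.
\]
Since the flow is irrotational, $du\wedge dx+dv\wedge dY=0$.
Therefore,
\[
d\Omega=\frac{2m}g\,du\wedge dv=-\frac{2m}g\,\Big|\frac{dw}{d\zeta}\Big|^2d\phi\wedge d\psi.
\]
Apply Stokes' theorem to the region between $\Gamma_1$ and the top.
There is no contribution from $\phi=-\infty$, by Lemma~\ref{lem:up}.
Since $m>0$ in the region, $\mathcal I<0$.
\end{proof}

\subsection{The fluid below the nodal arc}

Let $\mathcal G$ be the Dirichlet-to-Neumann operator on the upper edge of a strip of width $\beta$, with zero data on the lower edge.
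It is symmetric, it multiplies $e^{\lambda\tau}$ by $\lambda\cot\beta\lambda$ for $|\Re\lambda|<\pi/\beta$, and
\begin{equation}\label{eq:G}
\mathcal Gh(\tau)=\frac{h(\tau)}\beta+\int_0^\infty K(r)\big(2h(\tau)-h(\tau+r)-h(\tau-r)\big)\,dr,
\end{equation}
where
\[
K(r)=\frac{\pi}{4\beta^2\sinh^2(\pi r/2\beta)}=\sum_{j\ge1}\frac{\lambda_j}\beta e^{-\lambda_jr},\qquad \lambda_j=\frac{j\pi}\beta.
\]
Because $\beta\le\frac\pi2$, we have
\begin{equation}\label{eq:K}
\lambda_j\ge2,\qquad K(r)\le\frac1{\pi\sinh^2r}.
\end{equation}

\begin{lemma}\label{lem:below}
$\mathcal I\ge0$.
\end{lemma}

\begin{proof}
Let $J_1$ and $Z_1$ be the restrictions of $J$ and $Z$ to $(\tau_0,\tau_1)$, extended by zero.
Set $\rho=e^{-\tau}Z_1$ and $\eta=e^{-\tau}J_1$.
By \eqref{eq:Z} and \eqref{eq:touch}, $\rho\ge0$ is $C^{1,1}$, and $\eta=\rho'+2\rho$ is Lipschitz.

On $\Gamma_1$, we have $dx=e^{-\tau}\phi_\tau\,d\tau$.
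By Lemma~\ref{lem:nodal} and the Cauchy--Riemann equations, $\phi_\tau=\mathcal G\Psi$ on $(\tau_0,\tau_1)$.
Thus,
\begin{equation}\label{eq:pair}
\mathcal I=\int_\R\Psi\,\mathcal G\eta\,d\tau.
\end{equation}
To justify \eqref{eq:pair}, cut $\eta$ off near $\tau_0$ and $\tau_1$.
The truncations converge to $\eta$ in $H^1$, so their images under $\mathcal G$ converge in $L^1$, and the left side converges by dominated convergence.

Define $\tau_*$ by $\sigma(\tau_*)=4$.
By \eqref{eq:Z}, $e^\tau(Z'-Z)=\int_{\tau_0}^\tau e^s(\sigma-m)\,ds$.
This vanishes at $\tau_1$, and $m<1$, so $\sigma(\tau_0)<1$.
Consequently, for $\tau\ge\tau_*$,
\[
e^\tau(Z'-Z)\ge e^\tau\Big(\frac{\sigma(\tau)}4-1\Big)+e^{\tau_0}\Big(1-\frac{\sigma(\tau_0)}4\Big)>0.
\]
Hence, $\tau_1<\tau_*$ and $Z'(\tau_*)>0$.
Using \eqref{eq:Z}, we split $\Psi=\Psi_1+\Psi_2+\Psi_3$, where
\[
\Psi_1=J_1'-J_1,\qquad \Psi_2=(1-\sigma)\mathbf 1_{(\tau_0,\tau_*)},\qquad
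\Psi_3=(Z''-Z)\mathbf 1_{(\tau_1,\tau_*)}+\Psi\mathbf 1_{(\tau_*,\infty)}.
\]
Let $\mathcal I_1,\mathcal I_2,\mathcal I_3$ be the corresponding parts of \eqref{eq:pair}.

\medskip\noindent
{\it Step 1: the term $\mathcal I_1$.}
Write $\mathcal I_1=\int e^{-\tau}J_1\,\mathcal G(J_1'-J_1)$, and apply Plancherel's theorem to $e^{-\tau/2}J_1$.
With $\lambda=\frac12+i\omega$, the relevant multiplier is
\[
\Re\big[(\lambda-1)\lambda\cot\beta\lambda\big]=-\Big(\omega^2+\frac14\Big)\frac{\sin\beta}{\cosh2\beta\omega-\cos\beta}
\ge-\frac14\cot\frac\beta2\ge-\frac1{2\beta}.
\]
Here, we used $\cosh2\beta\omega-\cos\beta\ge(1-\cos\beta)(1+4\omega^2)$.
Next, integration by parts gives
\[
\int e^{-\tau}J_1^2=\int\rho\,(2J-J')=\int\rho\,(J+m-\sigma)=\int\rho\Big(\frac32Z+m-\sigma\Big).
\]
Since $m\le1$ and $Z\le\sigma/8$, we conclude that
\begin{equation}\label{eq:I1}
\mathcal I_1\ge-\frac1{2\beta}\int\rho\Big(1-\frac\sigma2\Big).
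\end{equation}

\noindent
{\it Step 2: the term $\mathcal I_2$.}
Let $h=(2+\sigma)\mathbf 1_{(\tau_0,\tau_*)}$.
In the sense of distributions,
\[
2\Psi_2-\Psi_2'=h-(1-\sigma(\tau_0))\,\delta_{\tau_0}-3\,\delta_{\tau_*}.
\]
The function $\rho\ge0$ vanishes at $\tau_0$ and $\tau_*$, so $\mathcal G\rho\le0$ at these points, by \eqref{eq:G}.
Hence,
\[
\mathcal I_2=\langle2\Psi_2-\Psi_2',\mathcal G\rho\rangle\ge\int\rho\,\mathcal Gh.
\]
Fix $\tau\in(\tau_0,\tau_*)$, and let $r_*=\tau_*-\tau$.
The second difference of $h$ in \eqref{eq:G} is non-negative for $r>r_*$.
For $r<r_*$, it is at least $-\sigma(\tau)(2\cosh3r-2)$.
Also,
\[
\frac{2\cosh3r-2}{\sinh^2r}=8\cosh r+\frac2{1+\cosh r}\le9\cosh r.
\]
By \eqref{eq:K} and $\frac1\pi\le\frac1{2\beta}$, it follows that
\begin{equation}\label{eq:I2}
\mathcal I_2\ge\frac1{2\beta}\int\rho\,\big(4+2\sigma-9\sigma\sinh(\tau_*-\tau)\big).
\end{equation}

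\noindent
{\it Step 3: the term $\mathcal I_3$.}
For $s>\tau_1$,
\[
\mathcal G\eta(s)=-\int K(s-\tau)(\rho'+2\rho)\,d\tau
=\sum_{j\ge1}\frac{\lambda_j(\lambda_j-2)}\beta\Big(\int e^{\lambda_j\tau}\rho\,d\tau\Big)e^{-\lambda_js}.
\]
All coefficients are non-negative, and the sum is integrable on $(\tau_1,\infty)$.
For $\lambda\ge2$, we use $\Psi\ge0$, $Z\ge0$, $Z'(\tau_*)>0$, and \eqref{eq:touch} to obtain
\[
\int e^{-\lambda s}\Psi_3\,ds\ge(\lambda^2-1)\int_{\tau_1}^{\tau_*}e^{-\lambda s}Z\,ds+e^{-\lambda\tau_*}(Z'+\lambda Z)(\tau_*)\ge0.
\]
Therefore, $\mathcal I_3\ge0$.

\medskip\noindent
{\it Step 4: the sum.}
Put $\xi=e^{\tau-\tau_*}$, so that $\sigma=4\xi^3$.
Adding \eqref{eq:I1} and \eqref{eq:I2}, we find
\[
\mathcal I\ge\frac1{2\beta}\int\rho\,\big(3-18\xi^2+10\xi^3+18\xi^4\big)\,d\tau.
\]
Since $(\xi-\frac12)^2(\xi+\frac14)\ge0$, we have $10\xi^3\ge\frac{15}2\xi^2-\frac58$.
The polynomial is therefore at least $\frac{19}8-\frac{21}2\xi^2+18\xi^4\ge\frac{19}8-\frac{49}{32}>0$.
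\end{proof}

\section{A priori bounds and existence over chutes}\label{sec:degree}

In this section, we fix $g>0$ and a chute, and we construct a strictly descending solution with the prescribed side lengths.
For $t\in[0,1]$ and an interval $I$ of the bottom, let
\[
\Lambda_t(I)=\frac1U\int_I\Big(\frac U{q(\phi,0)}\Big)^td\phi.
\]
Thus, $\Lambda_1$ is arc length.
Problem $(P_t)$ consists of \eqref{eq:main}, with $g$ replaced by $tg$, and the conditions
\begin{equation}\label{eq:len}
\Lambda_t([\phi_{j-1},\phi_j])=\ell_j,\qquad j=1,\dots,n.
\end{equation}
We write $d_j=\phi_j-\phi_{j-1}$, so that $d_1=d$.

\subsection{A priori bounds}

\begin{lemma}\label{lem:bounds}
Descending solutions of $(P_t)$ satisfy the following bounds, uniformly in $t$.
\begin{enumerate}
\item[(a)] $U\le C$, where $C$ depends only on $g,\beta,\ell$.
\item[(b)] If $U\ge U_*>0$, then, with $C$ depending only on $g,\beta,\ell,U_*$, we have $C^{-1}\le d\le C$, $\Theta\le Ce^{\pi\phi}$, and
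\begin{equation}\label{eq:Lam}
\Lambda_t(I)\le C(|I|^{1/3}+|I|),\qquad \Lambda_t([-d,\phi])\ge C^{-1}(\phi+d)^{2/3}\quad\text{for }\phi+d\ge1.
\end{equation}
\item[(c)] With $C$ depending on $g$ and on the chute, $U\ge C^{-1}$, $C^{-1}\le d_j\le C$, and $\|\mu\|_X\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $0\le\mu\le gU^{-3}\Theta$.
By Lemma~\ref{lem:up}, $\hat\Theta(\pi)=\hat B(\pi)\le\frac12e^{\pi d}$.
Together with $0\le\Theta\le\pi$, this yields
\begin{equation}\label{eq:mom}
\int_{-\infty}^{-d}\Theta\le\frac12,\qquad \hat\Theta(\tfrac\pi2)\le3e^{\pi d/2}.
\end{equation}
Since $\nu\ge0$, formula \eqref{eq:Theta}, Lemma~\ref{lem:zyg}, and H\"older's inequality give
\begin{equation}\label{eq:Lup}
\Lambda_t(I)\le CU^{-1}(|I|^{1/3}+|I|).
\end{equation}

(a) The condition $M=0$ implies
\[
\beta(e^{\pi d/2}-1)-\tfrac\pi2\le\tfrac\pi2\hat B(\tfrac\pi2)=\hat\mu(\tfrac\pi2)\le3gU^{-3}e^{\pi d/2}.
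\]
This bounds $U$ when $d$ exceeds a constant depending on $\beta$.
For smaller $d$, apply \eqref{eq:Lup} to the face.

(b) The first bound in \eqref{eq:Lam} is \eqref{eq:Lup}, and it gives $d\ge C^{-1}$.
By \eqref{eq:top} and \eqref{eq:mom},
\begin{equation}\label{eq:nu}
\nu,\ S*\nu,\ T*\nu\ \le\ C+\tfrac13\log\big(1+(\phi+d)_+\big).
\end{equation}
By Jensen's inequality, Lemma~\ref{lem:zyg}, and (a), the interval $[k-d,k+1-d]$ therefore has $\Lambda_t\ge C^{-1}(1+k)^{-1/3}$ for $k\ge0$.
Summation gives the second bound in \eqref{eq:Lam}, and hence $d\le C$.

Now, $e^{-\pi\phi}\mu$ is bounded in $L^1$, because $\hat\mu(\pi)\le C\hat\Theta(\pi)\le C$.
By \eqref{eq:M} and Young's inequality, $e^{-\pi\phi}\Theta$ is bounded in $L^2$, and hence so is $e^{-\pi\phi}\mu$.
A second application of Young's inequality bounds $e^{-\pi\phi}\Theta$ in $L^\infty$.

(c) Since $\hat B(\frac\pi2)=\frac2\pi\hat\mu(\frac\pi2)\ge0$, we have $\beta(e^{\pi d/2}-1)\ge\min_{j\ge2}|\alpha_j|$.
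Thus, $d\ge d_*$ for some $d_*\in(0,1]$ that depends only on the chute.
Also, $S(\xi)\le e^{\pi\xi/2}$ implies
\[
S*\nu(\phi)\le\tfrac2\pi e^{\pi\phi/2}\hat\mu(\tfrac\pi2)=e^{\pi\phi/2}\hat B(\tfrac\pi2)\le e^{\pi(\phi+d)/2}.
\]
Jensen's inequality on $[-d,d_*-d]$ now gives $\ell\ge C^{-1}/U$.
Hence, (b) applies, and \eqref{eq:len} and \eqref{eq:Lam} bound the $d_j$ from both sides.

It remains to bound $\mu$ for large $\phi$.
There, $C^{-1}\le-S*B\le\frac\pi2$.
By \eqref{eq:nu}, $\int_0^\phi T*\mu\le T*\nu(\phi)=O(\log\phi)$.
Thus, $0\le T*\mu\le\frac\pi4$ on $[0,\phi]$, except on a set of measure $O(\log\phi)$.
It follows that $\int_0^\phi\sin\Theta\ge C^{-1}\phi$ for $\phi\ge C$, and then \eqref{eq:main} gives $\mu\le C/\phi$.
\end{proof}

\subsection{The degree argument}

\begin{proposition}\label{prop:chute}
Problem $(P_1)$ has a strictly descending solution.
\end{proposition}

\begin{proof}
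{\it Step 1: a compact formulation.}
We use the coordinates $(\mu,\log U,\log d_1,\dots,\log d_n)$ on $\mathcal X=X\times\R^{n+1}$.
Let $\mathbf 1_-$ be the indicator function of $\{\phi<0\}$, and let $a=tg/U^3$.
Define
\[
\Theta^\circ=\Theta-Me^{\pi\phi/2}\mathbf 1_-,\qquad
\mathcal N=\frac{tg\sin\Theta^\circ}{U^3+3tg\int_{-\infty}^\phi|\sin\Theta^\circ|},\qquad
\mathcal W\mu=\mathbf 1_-\,\tilde T*(\mathbf 1_-\mu).
\]
By \eqref{eq:M} and \eqref{eq:down}, the function $\mathcal N-a\mathcal W\mu$ is $O(e^{3\pi\phi/2})$ as $\phi\to-\infty$ and $O(1/\phi)$ as $\phi\to+\infty$, uniformly on bounded subsets of $[0,1]\times\mathcal X$.
On such subsets, it is also locally equicontinuous on each closed half-line.
Hence, it defines a continuous compact map into $X$.

The operator $L_a=1-a\mathcal W$ is invertible on $X$.
It is the identity on $\phi>0$.
On $\phi<0$, conjugation by $e^{\pi\phi}$ turns it into a Wiener--Hopf operator with an $L^1$ kernel and symbol
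\[
1-a\,\frac{\tan\lambda}\lambda\Big|_{\lambda=\pi+i\omega}=1-\frac{ia\tanh\omega}{\pi+i\omega}.
\]
By Krein's theorem \cite{K62}, such an operator is invertible on $L^\infty$ of the half-line if its symbol has no zeros and has winding number zero.
This symbol has no zeros for any $a\ge0$, and so its winding number is zero by homotopy in $a$.

Consequently,
\[
\mathcal F_t=\Big(\mu-L_a^{-1}(\mathcal N-a\mathcal W\mu),\ M,\ \Big(\log\frac{\Lambda_t([\phi_{j-1},\phi_j])}{\ell_j}\Big)_{j=1}^n\Big)
\]
is a homotopy of compact perturbations of the identity of $\mathcal X$.
Its scalar components are continuous and bounded on bounded sets, by Lemma~\ref{lem:zyg}.
Its first component equals $L_a^{-1}(\mu-\mathcal N)$, so its zeros are exactly the solutions of $(P_t)$.

\medskip\noindent
{\it Step 2: the problem at $t=0$.}
Here, $\mu=0$ and $d_j=U\ell_j$.
The condition $M=0$ becomes
\[
\int_\R e^{-\pi Us/2}\alpha(s)\,ds=0,
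\]
where $\alpha(s)$ is the inclination of the chute.
Since $s\alpha(s)\le0$, the left side has a positive derivative in $U$.
It tends to $-\infty$ as $U\to0$ and to $+\infty$ as $U\to\infty$.
Hence, $\mathcal F_0$ has exactly one zero, which is non-degenerate and has index $\pm1$.
At this zero,
\[
\Theta(\phi)=-e^{\pi\phi/2}\int_\R\frac{e^{-\pi\xi/2}B(\xi)}{1+e^{\pi(\phi-\xi)}}\,d\xi.
\]
The numerator has integral zero and changes sign once, from positive to negative, while the denominator decreases strictly in $\xi$.
Thus, $\Theta>0$.
Also, $\Theta=-S*B<\frac\pi2$.

\medskip\noindent
{\it Step 3: continuation.}
Let $\mathcal M\subset[0,1]\times\mathcal X$ be the set of descending zeros.
It is closed, and it is bounded by Lemma~\ref{lem:bounds}, so it is compact.
By Proposition~\ref{prop:strict} and Step 2, its elements are strictly descending.

Every zero sufficiently close to a point of $\mathcal M$ also satisfies $0<\Theta<\pi$.
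This follows from Lemma~\ref{lem:up} near $-\infty$, from \eqref{eq:down} near $+\infty$, and from continuity on the remaining compact interval.
Hence, $\mathcal M$ has a bounded open neighborhood whose closure contains no other zeros.
By the homotopy invariance of the Leray--Schauder degree \cite{LS34}, the degree of $\mathcal F_t$ on the slices of this neighborhood is $\pm1$ for all $t$.
In particular, $\mathcal M$ contains a point with $t=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:pf1}

We approximate the weir by chutes and pass to the limit.

\medskip\noindent
{\it Step 1: convergence.}
Choose chutes $\mathbf b_k$ with the same bed and face as $\mathbf b$, and with their last vertex at $s=s_*$, whose inclinations converge to $\alpha$ in $L^1_{\rm loc}$.
Then, $\mathbf b_k\to\mathbf b$ locally uniformly.
Let $z_k$ be the maps given by Proposition~\ref{prop:chute}, with $z_k(0)=\mathbf b(0)$.
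On the bottom, $z_k(\phi)=\mathbf b_k(s_k(\phi))$, where $s_k$ is increasing.

By Corollary~\ref{cor:head}, either $U_k^3>4g$ or $U_k^{-1}\le b+3(4g)^{-1/3}$.
Hence, parts (a) and (b) of Lemma~\ref{lem:bounds} hold with constants independent of $k$.
In particular, the $s_k$ are equicontinuous, and all preimages of vertices lie in a fixed interval $[-R_0,R_0]$.
The $\mu_k$ are bounded, so the $\Theta_k$ are equicontinuous.

Along a subsequence, $U_k\to U>0$, the preimages of the foot converge to some $-d<0$, and $B_k\to B$ weak-$*$ in $L^\infty$.
Also, $s_k$, $\Theta_k$, and $\mu_k$ converge locally uniformly.
The limits satisfy \eqref{eq:Theta} and \eqref{eq:top}, with $0\le\Theta\le\min(\pi,Ce^{\pi\phi})$.
The function $B$ vanishes outside $[-R_0,R_0]$ and equals $\beta$ on $(-d,0)$.

By \eqref{eq:f}, $f_k\to f$ locally uniformly on $\overline{\mathbb S}\setminus[-R_0,R_0]$.
Thus, $z_k$ converges uniformly on the boundary of each large rectangle $[-R,R]\times[0,1]$, and hence inside it.
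The limit $z$ satisfies $z'=e^{-f}$, \eqref{eq:bern}, and $z(\phi)=\mathbf b(s(\phi))$ on the bottom, with $s$ non-decreasing.
By Lewy's theorem, it is holomorphic across the top.

If $\Theta\equiv0$, then $\mu=0$ and $S*B=0$.
This forces $B=0$, which is false.
Since $\Theta$ is analytic, $y_\phi=-q^{-1}\sin\Theta\le0$ has only isolated zeros on the top.
Therefore, the elevation of the surface decreases strictly.

\medskip\noindent
{\it Step 2: the end states.}
By \eqref{eq:f} and the exponential bound on $\Theta$, $w\to U_-:=U$ uniformly as $\phi\to-\infty$.
For large $\phi$, we have $q\ge U/2$, because $\nu\ge0$ and $f_2\to0$.
Hence, $y(\phi,1)-b_+=\int_0^1q^{-1}\cos\theta\,d\psi$ is bounded.
By \eqref{eq:bern}, the increasing surface speed has a finite limit $U_+>U_-$.
Thus, $\mu$ is bounded and integrable, so $\Theta=T*\mu-S*B\to0$, and $w\to U_+$ uniformly.

\medskip\noindent
{\it Step 3: injectivity.}
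The surface is a simple curve, because $y$ is strictly monotone on it.
The weir is simple, except that one vertical segment may be traversed twice.
Both curves run from $x=-\infty$ to $x=+\infty$, with horizontal asymptotes.
By the argument principle, the number of preimages in $\mathbb S$ of a point off these curves is
\[
\mathbf 1_{\text{above the weir}}-\mathbf 1_{\text{above the surface}}\le1.
\]
Since $z$ is an open map, it is injective in $\mathbb S$, and its image lies below the surface.
A half-disc at a point of the top covers the lower side of the surface near its image.
If that image lay on the weir, then points of $\mathbb S$ near the bottom would be mapped into the same set, contrary to injectivity.
Thus, the surface is disjoint from the weir, and $z$ satisfies Definition~\ref{def:flow}.
\hfill$\Box$

\section{Proof of Theorem~\ref{thm:2}}\label{sec:pf2}

We use the flow constructed in Section~\ref{sec:pf1}.
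Let $e(q)=q^{-1}+q^2/2g$.
This function decreases for $q^3<g$ and increases for $q^3>g$.
Bernoulli's law at the two ends gives
\[
e(U_-)=H=b_++e(U_+),\qquad U_-<U_+.
\]
If $b_+\ge0$, then $e(U_+)\le e(U_-)$, and so $F_-<1$.
If $b_+\le0$, then $e(U_+)\ge e(U_-)$, and so $F_+>1$.
This proves (i).
The weir lies below the descending surface, so $b<1/U_-$.
Hence, $F_-<1$ also when $b\ge h_c$.

To complete (ii), suppose that $U_+^3<g$.
For $c>U_+$, \eqref{eq:Phi} shows that, as $R\to+\infty$,
\[
\partial_\psi\Phi_c(R,\psi)\to\frac{(c-U_+)^2}{U_+}>0,\qquad
\Phi_c(R,0)\to(c-U_+)^2\Big(\frac{(c+U_+)^2}{4g}-\frac1{U_+}\Big).
\]
The second limit is negative if $c$ is close to $U_+$.
Fix such a $c$, then a large $R>R_0$, and then a large $k$.
For the $k$th chute, on the section $\phi=R$,
\[
\partial_\psi\Phi_c>0,\qquad q<c,\qquad \Phi_c(R,0)<0.
\]
By Lemma~\ref{lem:nomin}, $\Phi_c$ attains a negative minimum on $\{\phi\ge R\}$, and not on the bottom with $\phi>R$.
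The minimum is not in the interior, on the top, or on the section with $\psi>0$.
It is not at $(R,0)$ either, because $\partial_\phi\Phi_c(R,0)<0$ by \eqref{eq:Phib}.
This contradiction proves that $F_+\ge1$.

Finally, if $F_-<1$, then $U_k^3<4g$ for large $k$.
Part (iii) follows from Corollary~\ref{cor:head} in the limit, after restoring $Q$.
\hfill$\Box$

\section{An example: The triangular obstacle}\label{sec:ex}

We illustrate the theorems with the obstacles of \cite{DV89}.
Consider a triangle of height $b$ on a flat bed, with both base angles in $(0,\frac\pi2]$.
This family includes the Crump weir, whose slopes are $1:2$ and $1:5$.
By Theorem~\ref{thm:2}, a hydraulic fall exists for every value of $b/h_c$.

Its upstream depth $h_-=h_cF_-^{-2/3}$ satisfies $b<h_-<H<b+1.89\,h_c$.
Also, $H/h_c=F_+^{-2/3}+\frac12F_+^{4/3}$.
Therefore,
\[
\Big(\frac b{h_c}+1.89\Big)^{-3/2}<F_-<\Big(\frac b{h_c}\Big)^{-3/2},\qquad F_+^{4/3}>2\Big(\frac b{h_c}-1\Big).
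\]
In particular, $F_-\to0$ and $F_+\to\infty$ as the triangle grows at fixed discharge.
These flows are thus arbitrarily far from the near-critical regime.
The same bounds hold for trapezoids and rectangular blocks of any length.

\appendix

\section{The proof of Lemma~\ref{lem:up}}\label{app:A}

By \eqref{eq:M} with $M=0$, we have $\Theta=O(e^{\pi\phi})$.
Hence, $N=\mu-a\Theta=O(e^{2\pi\phi})$, and the same bounds hold for local H\"older norms.
Since $\hat T=\lambda^{-1}\tan\lambda$ and $\hat S=1/\cos\lambda$ for $|\Re\lambda|<\frac\pi2$, formula \eqref{eq:Theta} gives
\begin{equation}\label{eq:lap}
\lambda\cos\lambda\,\hat\Theta=\sin\lambda\,\hat\mu-\lambda\hat B
\end{equation}
for $0<\Re\lambda<\frac\pi2$.
By analytic continuation, \eqref{eq:lap} holds as far to the right as the transforms converge.

Let $\Delta(\lambda)=\lambda\cos\lambda-a\sin\lambda$.
The transform of $\theta(\cdot,\psi)$ is
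\[
\hat\theta=\frac{\sin(\lambda(1-\psi))\,\hat B-\sin(\lambda\psi)\,\hat\Theta}{\sin\lambda}
=\frac{\big(\lambda\cos(\lambda(1-\psi))-a\sin(\lambda(1-\psi))\big)\hat B-\sin(\lambda\psi)\,\hat N}{\Delta(\lambda)}.
\]
The first expression is holomorphic for $0<\Re\lambda<\pi$, and the second is meromorphic for $0<\Re\lambda<2\pi$.
If $\lambda\ne0$ is a zero of $\Delta$, then $\lambda^2$ is an eigenvalue of the self-adjoint problem $-h''=\lambda^2h$, $h(0)=0$, $h'(1)=ah(1)$, and so it is real.
Thus, $\kappa$ is the only zero with $\pi\le\Re\lambda<2\pi$, and it is simple.
The residue of $\hat\theta$ there is a multiple of $\sin\kappa\psi$, and it depends continuously on the data.

The coefficients of $\hat B$ and $\hat N$ are bounded for large $|\Im\lambda|$, and $\hat B$ and $\hat N$ are square integrable on vertical lines.
We move the inversion contour to $\Re\lambda=\frac{7\pi}4$.
This shows that $r=\theta-Ae^{\kappa\phi}\sin\kappa\psi$ satisfies $e^{-7\pi\phi/4}r\in L^2(\mathbb S)$, with a locally uniform bound.
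For $\phi<-d$, the harmonic function $r$ vanishes on the bottom and satisfies $r_\psi-ar=-N$ on the top.
Local Schauder estimates now give \eqref{eq:asym}.
Since $\kappa>\pi$, we may set $\lambda=\pi$ in \eqref{eq:lap}, and we obtain $\hat\Theta(\pi)=\hat B(\pi)$.

Finally, let the solution be descending.
Then, $A\ge0$, because $\sin\kappa<0$.
If $A=0$, then \eqref{eq:lap} holds at $\lambda=\frac{3\pi}2$, and it gives $\hat B(\frac{3\pi}2)=-\frac2{3\pi}\hat\mu(\frac{3\pi}2)\le0$.
However, $\hat B$ is strictly increasing on $(0,\infty)$, since $\phi B(\phi)\le0$, and $\hat B(\frac\pi2)=\frac2\pi\hat\mu(\frac\pi2)\ge0$.
This is a contradiction.
\hfill$\Box$

\section{The proof of Lemma~\ref{lem:zyg}}\label{app:B}

Write $B=B_1+B_2$, where $B_1=\beta\mathbf 1_{(-d,0)}$ and $B_2\le0$ is supported in $\phi\ge0$.
Let $\tau^{(1)}$ and $\tau^{(2)}$ be their contributions to $\Re f_2$ on the bottom.
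By \eqref{eq:f}, $\tau^{(1)}\ge0$ for $\phi>0$, and $\tau^{(2)}\ge0$ for $\phi<0$.
It therefore suffices to bound $\int_I\exp(\frac32|\tau^{(j)}|)$ for $j=1,2$.

Restrict $B_j$ to the interval of length four concentric with $I$, and extend it periodically.
On $I$, the function $\tau^{(j)}$ differs from the conjugate function of this extension by a uniformly bounded amount.
Each $B_j$ takes its values in an interval of length at most $\frac\pi2$, so after subtracting a constant we may assume that $|B_j|\le\frac\pi4$.
Zygmund's theorem \cite[Chapter VII, Theorem 2.11]{Z59} states that, if $h$ is periodic and $|h|\le1$, then the mean of $e^{p|\tilde h|}$ is at most $C_p$ for $p<\frac\pi2$, where $\tilde h$ is the conjugate function.
The choice $p=\frac{3\pi}8$ gives the result.
\hfill$\Box$

\end{document}
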